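\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ques}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\co}{\operatorname{co}}
\newcommand{\aco}{\operatorname{aco}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathbb P}

\begin{document}
\title[KMP in lattices and preduals]{The Krein--Milman property in order continuous Banach lattices and von Neumann preduals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Krein--Milman and Radon--Nikod\'ym properties coincide for closed bounded convex subsets, and hence for closed subspaces, of $L_1$, of every order continuous Banach lattice, and of the predual of every von Neumann algebra. The same holds in $L_1/H^1_0$ and in all twisted sums of these spaces. It follows that the two properties coincide for complemented subspaces of arbitrary Banach lattices. The proofs rest on an orthogonality argument for positive majorants of bushes and on a dichotomy for operators between arbitrary Banach spaces.
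\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

A closed bounded convex set has the \emph{Krein--Milman property} (KMP for short) if each of its non-empty closed convex subsets has an extreme point. J.~Lindenstrauss showed that the \emph{Radon--Nikod\'ym property} (RNP for short) implies the KMP. Whether the converse holds is a classical problem of Banach space geometry (see \cite{Bourgin, DU}, and \cite{AGGRR, LM} for recent accounts).

By a theorem of W.~Schachermayer \cite{S87}, this is a problem about convex combinations of slices: the only case left is that of a set in which all such combinations are large. The unit ball of a space with the strong diameter two property (SD2P for short) is the basic example. S.~Ciaci, J.~Langemets and A.~Lissitsin \cite{CLL} studied when convex series of slices reach the unit sphere, which produces large faces, and recalled the question of whether a Banach space with the Daugavet property can be strictly convex. Such a space has since been found \cite{DKP}. Thus the unit ball itself may have as many extreme points as possible, and a set without extreme points has to be sought inside it.

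The known positive results are of two kinds. The first kind uses a structure carried by the whole space. The KMP implies the RNP for dual spaces \cite{HM}, for Banach lattices \cite{BT}, for preduals of von Neumann algebras \cite{Chu} (see also \cite{Caselles}), and for spaces isomorphic to their squares \cite{S85}. These theorems say nothing about subspaces. Results of the second kind hold for all closed bounded convex subsets of a space, and so pass to subspaces. Besides strongly regular spaces, they cover spaces with an unconditional basis or a suitable unconditional decomposition \cite{James, RW, S87} and the spaces $C(\omega^{\omega^k})$ \cite{PP}. In $L_1$, which does not embed into a space with an unconditional basis, S.~Argyros and I.~Deliyanni \cite{AD} proved the equivalence for subsets of the positive cone. To our knowledge, the case of general subspaces of $L_1$ has not been settled. It includes the spaces of Bourgain--Rosenthal \cite{BR} and Kadets--Werner \cite{KW}, which have the Schur property and fail the RNP.

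The aim of this paper is to settle that case, and to show that the theorems of Bourgain--Talagrand and Chu have versions of the second kind.

\begin{theorem*}
The KMP and the RNP are equivalent for the closed bounded convex subsets, and hence for the closed subspaces, of each of the following spaces:
\begin{itemize}
\item[(a)] an order continuous Banach lattice;
\item[(b)] the predual $M_*$ of a von Neumann algebra, and more generally $M_*/N$, where $N$ has the RNP and is complemented in its bidual;
\item[(c)] a space obtained from those in \textup{(a)} and \textup{(b)} and from strongly regular spaces by finitely many passages to subspaces and twisted sums.
\end{itemize}
\end{theorem*}

The problem for arbitrary Banach spaces is not decided here.

Our sets without extreme points consist of barycentres of measures on the branches of a bush. This scheme comes from \cite{AD, Bourgain, James, RW}. It works provided that the contributions of different subtrees cannot cancel, which was previously ensured by unconditionality or by positivity. Neither is available for a general subset of $L_1$. We instead dominate the bush by a positive one and let different subtrees move at different times. The integral of the product of their majorants then stays bounded, and this forces their singular parts to be disjoint, much as in Kakutani's dichotomy for product measures. The second new ingredient is a dichotomy for arbitrary operators (Theorem~\ref{thm: dichotomy}), which transfers the result from one space to another.

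The paper is arranged as follows. Section~\ref{sec: prelim} introduces bushes and gives a criterion for the absence of extreme points. Section~\ref{sec: dichotomy} contains the dichotomy. Parts (b), (a) and (c) of the theorem are proved in Sections~\ref{sec: preduals}, \ref{sec: lattices} and \ref{sec: sums}, respectively. Section~\ref{sec: examples} gives applications to complemented subspaces of lattices, translation invariant spaces and spaces with the SD2P.

We close with some notation. All Banach spaces are regarded as real spaces and all operators are bounded and linear. We write $\co$ and $\aco$ for the convex and the absolutely convex hull. Unless a measure is specified, $L_1$ is a separable $L_1$-space over a probability space $(\Omega,\PP)$, and
$$\D:=\Big\{g\in L_1: g\ge0,\ \int g\,d\PP=1\Big\}.$$
A closed bounded convex set has the RNP if and only if every martingale with values in it converges almost everywhere, and it is enough to test martingales adapted to finite $\sigma$-algebras \cite[Chapter~2]{Bourgin}. We call a closed bounded convex set \emph{exceptional} if it has the KMP and fails the RNP. Every exceptional set contains a separable exceptional set.

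\section{Preliminary results}\label{sec: prelim}

A closed bounded convex set is \emph{strongly regular} if each of its non-empty convex subsets has averages of slices of arbitrarily small diameter.

\begin{theorem}[Schachermayer \cite{S87}]\label{thm: S}
An exceptional set is not strongly regular.
\end{theorem}

The fact that the failure of strong regularity is witnessed by an operator on $L_1$ goes back to \cite{GGMS}. We include a proof of the form that we need.

\begin{lemma}\label{lem: T}
Let $C\subset X$ be a closed bounded convex set which is not strongly regular. There are an operator $T:L_1\to X$ and $\delta>0$ such that $T(\D)\subset C$ and $\diam T(O)>2\delta$ for every non-empty relatively weakly open set $O\subset\D$.
\end{lemma}
\begin{proof}
Fix a non-empty convex set $W\subset C$ and $\delta>0$ such that all averages of slices of $W$ have diameter greater than $6\delta$. Every slice of $W^k$ contains a product of slices of $W$. By the separation theorem, every $w\in W^k$ therefore belongs to
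\begin{equation}\label{eq: far}
\overline{\co}\Big\{v\in W^k:\Big\|\frac1k\sum_{i=1}^k(v_i-w_i)\Big\|>3\delta\Big\}.
\end{equation}

Let $(k_n)$ take every positive integer value infinitely often. We construct finite probability spaces $(\Omega_n,\PP_n)$ and maps $\xi_n:\Omega_n\to W$, starting from a singleton. Put $k=k_n$. For $\mathbf s\in\Omega_n^k$ apply \eqref{eq: far} to $w=(\xi_n(s_i))_{i\le k}$, and approximate each coordinate of $w$ within $2^{-n}$ by a convex combination $\sum_lp^{\mathbf s}_lv^{\mathbf s,l}$ with positive coefficients. Let $\Omega_{n+1}$ consist of the triples $(\mathbf s,l,i)$ with $i\le k$, and set
$$\PP_{n+1}(\mathbf s,l,i):=\tfrac1k\,\PP_n^{\otimes k}(\mathbf s)\,p^{\mathbf s}_l,\qquad \xi_{n+1}(\mathbf s,l,i):=v^{\mathbf s,l}_i.$$
The map $(\mathbf s,l,i)\mapsto s_i$ preserves measure. Let $(\Omega,\PP)$ be the inverse limit, and regard $\Omega_n$ as a partition of $\Omega$. Then $\|\mathbb E(\xi_{n+1}|\Omega_n)-\xi_n\|\le2^{-n}$. Hence $Tg:=\lim_n\int g\xi_n\,d\PP$ defines an operator with $T(\D)\subset C$ and
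\begin{equation}\label{eq: atoms}
\|T(\chi_s/\PP(s))-\xi_n(s)\|\le2^{1-n}\quad\text{for }s\in\Omega_n.
\end{equation}

Let $O$ be given. Partition $\Omega$ into sets on which the functions of $L_\infty$ defining a basic neighbourhood inside $O$ are almost constant. Approximating the masses of these sets by rationals, we find sets $A_1,\ldots,A_k$ of positive measure, repetitions allowed, such that $\frac1k\sum_i g_i\in O$ whenever $g_i\in\D$ is supported in $A_i$.

Fix $\eps\in(0,1)$ and let $G_{n,i}$ be the union of those $s\in\Omega_n$ for which $\PP(A_i|s)>1-\eps$. By martingale convergence, $\PP(G_{n,i}\triangle A_i)\to0$. Let $n\to\infty$ with $k_n=k$, and choose $(\mathbf s,l)$ at random. The probability that $s_i\subset G_{n,i}$ for all $i$ tends to $\prod_i\PP(A_i)>0$. The probability that, for some $i$, we have $s_i\subset G_{n,i}$ but $(\mathbf s,l,i)\not\subset G_{n+1,i}$ is at most $k\sum_i\PP(G_{n,i}\setminus G_{n+1,i})$, which tends to $0$. So there is $(\mathbf s,l)$ with $s_i\subset G_{n,i}$ and $(\mathbf s,l,i)\subset G_{n+1,i}$ for all $i$. Let $g_i$ and $g_i'$ be the normalized indicators of the intersections of these two atoms with $A_i$. If $\eps$ is small and $n$ is large, then \eqref{eq: far} and \eqref{eq: atoms} give $\|\frac1k\sum_iT(g_i-g_i')\|>2\delta$.
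\end{proof}

By a \emph{tree} we mean a rooted tree in which every node has finitely many children, and at least one. We enumerate its nodes level by level as $s_1,s_2,\ldots$ and think of it as built in steps, where step $n$ attaches the children of $s_n$. Let $\mathcal L_n$ be the set of leaves after $n$ steps, so that $\mathcal L_0=\{s_1\}$. The branches form a compact metrizable space. We denote by $[t]$ the set of branches through $t$ and by $b|j$ the node of level $j$ on the branch $b$. For a probability measure $\mu$ on the branches with $\mu[t]>0$, we write $\mu_t$ for $\mu$ conditioned on $[t]$.

\begin{definition}\label{def: bush}
Let $(x_t)$ be a bounded family in $X$ indexed by a tree, and put
$$F_n:=\{x_t-x_{s_n}: t\text{ is a child of }s_n\},\qquad \bar x_n(\mu):=\sum_{t\in \mathcal L_n}\mu[t]x_t.$$
The family is a \emph{bush} if $\sum_n\dist(0,\co F_n)<\infty$. A probability measure $\mu$ is \emph{convergent} if $\bar x(\mu):=\lim_n\bar x_n(\mu)$ exists in norm. The convex set of all these limits is the \emph{core} of the bush. We say that the bush is
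\begin{itemize}
\item[(a)] \emph{separated} if $\inf\{\|f\|:f\in\bigcup_nF_n\}>0$;
\item[(b)] \emph{tight} if $\bar x_n(\mu)\to z$ in norm whenever $\mu^j\to\mu$ weak$^*$, $n_j\to\infty$ and $z$ is a weak cluster point of $(\bar x_{n_j}(\mu^j))_j$;
\item[(c)] \emph{divisible} if $\mu_t$ is convergent whenever $\mu$ is convergent and $\mu[t]>0$.
\end{itemize}
\end{definition}

The image of a bush under an operator is a bush, and
\begin{equation}\label{eq: increments}
\bar x_n(\mu)-\bar x_{n-1}(\mu)\in\aco F_n.
\end{equation}
For a separated bush no Dirac measure $\delta_b$ is convergent. For a tight bush, $\mu^j\to\mu$ and $\bar x(\mu^j)\to z$ imply $\bar x(\mu)=z$. In particular, its core is closed.

\begin{lemma}\label{lem: martingale}
For every bush there is a probability measure $\nu$ of full support such that every $\nu_t$ is convergent and $\|\bar x(\nu_{b|j})-x_{b|j}\|\to0$ for every branch $b$. In particular, the core is non-empty. If the bush is separated, then $b\mapsto\bar x(\nu_{b|j})$ is an everywhere divergent martingale with values in the core.
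\end{lemma}
\begin{proof}
Give the children of $s_n$ strictly positive weights $p_t$ of sum one so that the numbers $\eps_n:=\|\sum_tp_t(x_t-x_{s_n})\|$ are summable. Let $\nu$ have these transition probabilities. If $t=s_k$, then $\bar x_{k-1}(\nu_t)=x_t$, and for $n\ge k$ the $n$-th increment has norm at most $\eps_n$. All the claims follow.
\end{proof}

\begin{proposition}\label{prop: criterion}
The core of a separated, tight and divisible bush is a non-empty closed bounded convex set without extreme points.
\end{proposition}
\begin{proof}
Suppose that $z=\bar x(\mu)$ is an extreme point. By divisibility, $z=\sum_t\mu[t]\bar x(\mu_t)$, where $t$ runs over the nodes of positive measure on any fixed level. Hence $\bar x(\mu_t)=z$ whenever $\mu[t]>0$. If $b$ is in the support of $\mu$, then $\mu_{b|j}\to\delta_b$. By tightness $\delta_b$ is convergent, which is a contradiction.
\end{proof}

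A \emph{rule} prescribes, before each step $n$, a weak neighbourhood of zero which depends only on the part of the bush already built. A bush \emph{obeys} the rule if every $F_n$ lies in the neighbourhood prescribed for step $n$. Rules can be pulled back through operators. Finitely many rules can be imposed at once, and so can countably many if the $k$-th one acts only after step $k$.

\begin{lemma}\label{lem: existence}
Let $T$ be as in Lemma~\ref{lem: T}. Every rule in $L_1$ is obeyed by some bush $(g_t)$ in $\D$ for which $(Tg_t)$ is separated.
\end{lemma}
\begin{proof}
Start from any point of $\D$. If $V$ is prescribed for step $n$, then $g_{s_n}$ lies in the weak closure of
$$\{g\in\D\cap(g_{s_n}+V):\|Tg-Tg_{s_n}\|>\delta\}.$$
By Mazur's theorem, the convex hull of some finite subset is within $2^{-n}$ of $g_{s_n}$. Take its elements as the children.
\end{proof}

\begin{lemma}\label{lem: tight}
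In a separable Banach space $X$ there is a rule such that every bush obeying it is tight.
\end{lemma}
\begin{proof}
Let $(z_i)$ be dense in $X$. After step $n$ choose a finite set $\Phi_n\subset B_{X^*}$, containing the earlier ones, which computes the norm within $2^{-n}$ on the compact set $\co\{x_t:t\in \mathcal L_n\}-\{z_1,\ldots,z_n\}$. Require that $|f|<2^{-n}$ on $F_{n+1}$ for all $f\in\Phi_n$.

In the situation of Definition~\ref{def: bush}(b), \eqref{eq: increments} gives $|f(\bar x_{n_j}(\mu^j)-\bar x_n(\mu^j))|\le2^{1-n}$ for $f\in\Phi_n$ and $n_j\ge n$. Hence $|f(z-\bar x_n(\mu))|\le2^{1-n}$, and so
$$\|\bar x_n(\mu)-z_i\|\le\|z-z_i\|+3\cdot2^{-n}\quad\text{for }i\le n.$$
It remains to take $z_i$ close to $z$.
\end{proof}

\section{A dichotomy for operators}\label{sec: dichotomy}

The next lemma shows that, along suitable bushes, an operator detects convergence unless it is compact on a set failing the RNP.

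\begin{lemma}\label{lem: control}
Let $Q:X\to Y$ be an operator and $C\subset X$ a closed bounded convex set. Suppose that every closed convex subset of $C$ with relatively compact image under $Q$ has the RNP. Then there is a rule such that, for every bush $(x_t)$ in $C$ obeying it, $(x_t)$ and $(Qx_t)$ have the same convergent measures.
\end{lemma}
\begin{proof}
Fix $l\in\mathbb N$. In $C\times\mathbb N$ call $(v,k+1)$ an \emph{$l$-successor} of $(u,k)$ if
$$\|v-u\|>1/l\quad\text{and}\quad\|Qv-Qu\|<2^{-k}.$$
For $G\subset C\times\mathbb N$, let $G'$ consist of those $(u,k)\in G$ for which $u$ is in the weak closure of the set of first coordinates of its $l$-successors in $G$.

Suppose that $G'=G\ne\emptyset$. As in Lemma~\ref{lem: existence}, we obtain a bush in $C$ in which the children of each node are its $l$-successors. This bush is separated. Its image under $Q$ is totally bounded, because the levels are finite and the image of a step from level $j$ has norm less than $2^{-j}$. Its closed convex hull therefore has relatively compact image, and fails the RNP by Lemma~\ref{lem: martingale}. This contradicts the hypothesis.

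Consequently the transfinite derived sets of $C\times\mathbb N$ are eventually empty. Let $\rho_l(u,k)$ be the index of the last one containing $(u,k)$. There is an absolutely convex weakly open neighbourhood $U_l(u,k)$ of zero such that
\begin{equation}\label{eq: rank}
\rho_l(v,k+1)<\rho_l(u,k)
\end{equation}
whenever $(v,k+1)$ is an $l$-successor of $(u,k)$ and $v-u\in U_l(u,k)$. Put $U^n(u):=\bigcap_{k,l\le n}U_l(u,k)$.

We now define the rule. Let $V_0:=X$. After step $n\ge1$, cover the compact set $\co\{x_t:t\in \mathcal L_n\}$ by finitely many sets
$$u+\big(\tfrac12U^n(u)\cap V_{n-1}\cap\{x:\|x\|<2^{-n}\}\big),\qquad u\in N_n\subset C.$$
Require that
$$F_{n+1}\subset V_n:=\tfrac12V_{n-1}\cap\bigcap_{u\in N_n}\tfrac16U^n(u).$$

Let $(x_t)$ obey this rule and let $(Q\bar x_n(\mu))$ converge. Let $u_n\in N_n$ be the centre of a member of the cover containing $\bar x_n(\mu)$. For $n'>n$ we have $u_{n'}-\bar x_{n'}(\mu)\in V_n$ and, by \eqref{eq: increments}, $\bar x_{n'}(\mu)-\bar x_n(\mu)\in2V_n$. Therefore
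$$u_{n'}-u_n\in3V_n+\tfrac12U^n(u_n)\subset U^n(u_n).$$
If $(\bar x_n(\mu))$ diverges, then $(u_n)$ is not Cauchy, whereas $(Qu_n)$ is. So there are $l$ and $l\le n_1<n_2<\cdots$ such that $(u_{n_{k+1}},k+1)$ is an $l$-successor of $(u_{n_k},k)$ for every $k$. By \eqref{eq: rank}, the ordinals $\rho_l(u_{n_k},k)$ decrease strictly, which is impossible.
\end{proof}

\begin{theorem}\label{thm: dichotomy}
Let $Q:X\to Y$ be an operator and $C\subset X$ an exceptional set. At least one of the following holds:
\begin{itemize}
\item[(a)] $C$ has an exceptional subset whose image under $Q$ is relatively compact;
\item[(b)] $Y\oplus\ell_2$ contains an exceptional set.
\end{itemize}
\end{theorem}
\begin{proof}
We may assume that $X$ and $Y$ are separable. Suppose that (a) fails, so that Lemma~\ref{lem: control} applies. Fix an injective operator $J:X\to\ell_2$ and put $\tilde Q:=(Q,J)$. By Theorem~\ref{thm: S} and Lemmas~\ref{lem: T}, \ref{lem: existence}, \ref{lem: tight} and \ref{lem: control}, there is a separated bush $(x_t)$ in $C$ such that $(x_t)$ and $(\tilde Qx_t)$ are tight and have the same convergent measures. Their cores $D$ and $\tilde D$ are closed, and $\tilde Q$ is a continuous affine bijection of $D$ onto $\tilde D$. Since $D\subset C$ has the KMP, so does $\tilde D$.

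If $\tilde D$ had the RNP, then Lemma~\ref{lem: martingale} would give a branch $b$ along which $\tilde Qx_{b|j}$ converges. Then $\delta_b$ would be convergent for both bushes, although $(x_t)$ is separated. Thus $\tilde D$ is exceptional.
\end{proof}

For a quotient map, alternative (a) leads back to the kernel.

\begin{lemma}\label{lem: kernel}
Let $Q:X\to X/N$ be a quotient map and $D\subset X$ a closed bounded convex set which fails the RNP and has relatively compact image. Then $N\oplus\ell_2$ contains a closed bounded convex set which fails the RNP, and which has the KMP if $D$ does.
\end{lemma}
\begin{proof}
Choose a compact convex set $K\subset X$ with $Q(K)\supset Q(D)$ and an injective operator $J$ from the closed span of $K$ into $\ell_2$. The set
$$\tilde D:=\{(y,Jk):y\in N,\ k\in K,\ y+k\in D\}$$
is closed, bounded and convex. The affine map $(y,Jk)\mapsto y+k$ takes closed subsets of $\tilde D$ to closed subsets of $D$ and has compact fibres. Suppose that $D$ has the KMP. Then the image of a non-empty closed convex set $F\subset\tilde D$ has an extreme point. The fibre in $F$ over this point is a compact face of $F$, so $F$ has an extreme point.

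Let $(\xi_n)$ be a divergent martingale in $D$, adapted to finite $\sigma$-algebras $\mathcal F_n$. Choose $\mathcal F_n$-measurable maps $k_n$ into $K$ with $Qk_n=Q\xi_n$. Along a subsequence of indices $j$, the limits $\kappa_n:=\lim_j\mathbb E(k_j|\mathcal F_n)$ exist for all $n$. They form a martingale in $K$, necessarily convergent, with $Q\kappa_n=Q\xi_n$. Hence $(\xi_n-\kappa_n,J\kappa_n)$ is a divergent martingale in $\tilde D$.
\end{proof}

\section{Preduals of von Neumann algebras}\label{sec: preduals}

Let $M$ be a von Neumann algebra and $M_*^h$ the hermitian part of its predual. As a real space, $M_*$ is isomorphic to $(M\oplus M)_*^h$, so it is enough to work with hermitian functionals. We begin with a version of Krickeberg's decomposition of martingales.

\begin{lemma}\label{lem: majorant}
For every operator $U:L_1\to M_*^h$ there is an operator $R:L_1\to M_*^h$ such that $\|R\|\le\|U\|$ and $\pm Ug\le Rg$ for all $g\ge0$.
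\end{lemma}
\begin{proof}
Take increasing finite $\sigma$-algebras $\mathcal F_n$ which generate the measure algebra, and put
$$R_ng:=\sum_{A\text{ atom of }\mathcal F_n}\Big(\int_Ag\,d\PP\Big)\,\big|U(\chi_A/\PP(A))\big|.$$
Then $\|R_n\|\le\|U\|$ and $\pm U\mathbb E(g|\mathcal F_n)\le R_ng$ for $g\ge0$. Take a pointwise weak$^*$ cluster point of $(R_n)$, with values in $M^*$, and compose it with the positive contractive projection of $M^*$ onto $M_*$.
\end{proof}

In the next two lemmas $\varphi$ is a faithful normal state on $M$. For a positive functional $m$ and $a,c\in M$ we write
$$\|c\|_m:=m(c^*c)^{1/2},\qquad m^c(h):=m(c^*hc),\qquad\varphi_a(h):=\tfrac12\varphi(ah+ha).$$
If $\|m\|\le1$ and $\|c\|\le1$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq: compress}
\|m-m^c\|\le2\|1-c\|_m.
\end{equation}
If $\pm y\le m$ and $\|m\|\le1$, then the same inequality for $(m\pm y)/2$ gives
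\begin{equation}\label{eq: CS}
|y(c)|\le\|c\|_m\quad\text{for all }c\in M.
\end{equation}

We use the two Radon--Nikod\'ym theorems of Sakai \cite[1.24.3 and 1.24.4]{Sakai}. If $0\le\psi\le\omega$ are normal functionals, then there are $0\le c\le1$ and $0\le a\le1$ in $M$ such that $\psi(h)=\omega(chc)=\frac12\omega(ah+ha)$ for all $h\in M$. Call a positive normal functional \emph{dominated} if it is at most a multiple of $\varphi$. Every dominated functional thus equals $\varphi_a$ for some $a\ge0$.

\begin{lemma}\label{lem: dominated}
For every positive $m\in M_*$ and $\eps>0$ there is $0\le c\le1$ such that $m^c$ is dominated and $\|1-c\|_m<\eps$.
\end{lemma}
\begin{proof}
The dominated functionals are dense in the positive cone of $M_*$. Indeed, represent $M$ with a cyclic and separating vector $\xi$ for $\varphi$. The vector functionals of $M'\xi$ are dominated and $M'\xi$ is dense. So a self-adjoint element on which all dominated functionals are non-negative is positive, and the separation theorem applies.

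Take a dominated $\psi$ with $\|m-\psi\|<\eps^2$ and put $\omega:=\psi+(m-\psi)_+$. Then $m\le\omega$, and $\psi=\omega^c$ for some $0\le c\le1$. Hence $m^c\le\psi$ and $\|1-c\|_m^2\le\omega(1-c^2)=\omega(1)-\psi(1)<\eps^2$.
\end{proof}

The following estimate excludes cancellation. In the commutative case $\psi_1(a)$ is the integral of the product of the densities of $\psi_0$ and $\psi_1$, and the conclusion expresses uniform integrability of $y_0$ up to a small error.

\begin{lemma}\label{lem: estimate}
For every $z\in M_*^h$, $K>0$ and $\eta\in(0,1]$ there is $A>0$ with the following property. Let $y_0,y_1\in M_*^h$, let $m_0,m_1,\psi_0,\psi_1\in M_*$ be positive and of norm at most one, and let $a\in M$ be positive. Suppose that
\begin{gather*}
\pm y_i\le m_i,\qquad\|m_i-\psi_i\|\le\eta\quad(i=0,1),\qquad\|y_0+y_1-z\|\le\eta,\\
\psi_0=\varphi_a,\qquad\psi_1(a)\le K.
\end{gather*}
Then, for every self-adjoint $h\in B_M$,
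$$|y_0(h)|\le4\eta+2\big(A\|h\|_\varphi+2\eta\big)^{1/2}.$$
\end{lemma}
\begin{proof}
Since $\varphi$ is faithful, there is $\Lambda\ge K/\eta$ such that $|z|(p)\le\eta$ for every projection $p$ with $\varphi(p)\le1/\Lambda$. Put $A:=\Lambda^{1/2}e^{1/\eta^2}$. We have
$$\int_0^\infty\varphi\big(\chi_{(\lambda,\infty)}(a)\big)\,d\lambda=\varphi(a)\le1<\int_\Lambda^{A^2}\frac{\eta^2}{\lambda}\,d\lambda.$$
So there is $\lambda\in[\Lambda,A^2]$ such that $p:=\chi_{(\lambda,\infty)}(a)$ satisfies $\lambda\varphi(p)\le\eta^2$. Put $q:=1-p$ and write $h=php+phq+qh$.

As $p\le a/\lambda$, we have $m_1(p)\le K/\lambda+\eta\le2\eta$. Therefore
$$|y_0(php)|\le|z|(p)+\eta+m_1(p)\le4\eta.$$
Next, $\|aq\|_\varphi^2\le\lambda\varphi(a)\le\lambda$, and so
$$\psi_0(qh^2q)=\operatorname{Re}\varphi(aq\,h^2q)\le\|aq\|_\varphi\|h^2q\|_\varphi\le\lambda^{1/2}\big(\|h\|_\varphi+\varphi(p)^{1/2}\big)\le A\|h\|_\varphi+\eta.$$
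Thus $\|hq\|_{m_0}^2\le A\|h\|_\varphi+2\eta$. By \eqref{eq: CS}, both $|y_0(phq)|$ and $|y_0(qh)|=|y_0(hq)|$ are at most $\|hq\|_{m_0}$.
\end{proof}

\begin{proposition}\label{prop: divisible}
Let $M$ be any von Neumann algebra and $U:L_1\to M_*$ an operator. There is a rule such that $(Ug_t)$ is divisible for every bush $(g_t)$ in $\D$ obeying it.
\end{proposition}
\begin{proof}
We may assume that $U$ takes hermitian values and $\|U\|\le1$. Let $R$ be given by Lemma~\ref{lem: majorant}. By separability there is a normal state $\varphi$ whose support $e$ dominates the support of $Rg$ for every $g\in\D$. As $0\le Rg\pm Ug\le2Rg$, the functionals $Ug$ also belong to $eM_*e$. Replacing $M$ by $eMe$, we may assume that $\varphi$ is faithful. Write $y_t:=Ug_t$ and $m_t:=Rg_t$. We first impose the rule of Lemma~\ref{lem: tight}, in the closure of $U(L_1)$, so that $(y_t)$ is tight.

Fix $k\ge1$. We describe a further rule, acting after step $k$. For $n\ge k$, call two nodes of $\mathcal L_n$ \emph{unrelated} if they descend from different members of $\mathcal L_k$, a node being counted among its own descendants. The rule produces a constant $K$ and, for $t\in\bigcup_{n\ge k}\mathcal L_n$, contractions $c_t$ and positive elements $a_t$ such that
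\begin{gather}
\psi_t:=m_t^{c_t}=\varphi_{a_t},\qquad\|1-c_t\|_{m_t}<\frac1{2k},\label{eq: one}\\
\psi_t(a_{t'})<K\quad\text{for unrelated }t,t'\in \mathcal L_n.\label{eq: two}
\end{gather}
Observe that $\psi_t(a_{t'})=\psi_{t'}(a_t)$. On $\mathcal L_k$ we obtain \eqref{eq: one} from Lemma~\ref{lem: dominated}, and then we choose $K$ so that \eqref{eq: two} holds.

At step $n>k$ put $s=s_n$, and require every child $t$ of $s$ to satisfy
$$\|1-c_s\|_{m_t}<\frac1{2k}\quad\text{and}\quad m_t(c_s^*a_{t'}c_s)<K$$
for all $t'\in \mathcal L_{n-1}$ unrelated to $s$. These are finitely many weakly open conditions on $m_t$, and $m_s$ satisfies them, so they can be enforced by a rule. Once a child $t$ has been chosen, apply Lemma~\ref{lem: dominated} to $m:=m_t^{c_s}$ to obtain $c$, and put $c_t:=cc_s$. Then $\psi_t=m^c$ is dominated, which provides $a_t$. Moreover
$$\|1-c_t\|_{m_t}\le\|1-c_s\|_{m_t}+\|1-c\|_m,\qquad\|\psi_t-m\|\le2\|1-c\|_m.$$
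If $\|1-c\|_m$ is small enough, then \eqref{eq: one} and, by symmetry, \eqref{eq: two} hold on $\mathcal L_n$. We impose these rules for all $k$.

Let $(g_t)$ obey all the rules, let $\bar y_n(\mu)\to z$, and let $\mu[s]>0$. Take any $k$ such that $s$ is present after step $k$. For $n\ge k$, split $\mathcal L_n$ into the set $I_0$ of descendants of $s$ and its complement $I_1$. Each member of $I_0$ is unrelated to each member of $I_1$. By \eqref{eq: compress}, \eqref{eq: one} and \eqref{eq: two}, for all large $n$ Lemma~\ref{lem: estimate} applies, with $\eta=1/k$, to
$$\sum_{t\in I_i}\mu[t]y_t,\quad\sum_{t\in I_i}\mu[t]m_t,\quad\sum_{t\in I_i}\mu[t]\psi_t\quad(i=0,1),\qquad a=\sum_{t\in I_0}\mu[t]a_t.$$
For $i=0$ the first of these sums is $\mu[s]\bar y_n(\mu_s)$. Let $y\in M^*$ be a weak$^*$ cluster point of this sequence. For every large $k$ we obtain a constant $A_k$ such that
$$|y(h)|\le4/k+2\big(A_k\|h\|_\varphi+2/k\big)^{1/2}\quad\text{for all self-adjoint }h\in B_M.$$
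Hence $y(p_\alpha)\to0$ for every net of projections decreasing to zero, that is, $y$ is normal. Thus $(\bar y_n(\mu_s))$ has a weak cluster point in $M_*$, which lies in the closure of $U(L_1)$. By tightness, $\mu_s$ is convergent.
\end{proof}

\begin{theorem}\label{thm: preduals}
Let $M$ be a von Neumann algebra and let $N\subset M_*$ be a closed subspace, possibly zero, which has the RNP and is complemented in its bidual. Then $M_*/N$ contains no exceptional set.
\end{theorem}
\begin{proof}
Suppose that $C\subset M_*/N$ is exceptional. By Theorem~\ref{thm: S} we can take $T$ as in Lemma~\ref{lem: T}. Lindenstrauss' lifting principle \cite{Lin} states that an operator from an $L_1$-space lifts through any quotient map whose kernel is complemented in its bidual. So $T=QU$, where $Q$ is the quotient map and $U:L_1\to M_*$.

Since $N\oplus\ell_2$ has the RNP, Lemma~\ref{lem: kernel} shows that $Q$ and $\overline{U(\D)}$ satisfy the hypothesis of Lemma~\ref{lem: control}. By Lemma~\ref{lem: existence}, there is a bush $(g_t)$ in $\D$ such that $(Tg_t)$ is separated and tight, $(Ug_t)$ is divisible, and these two bushes have the same convergent measures. Then $(Tg_t)$ is divisible as well. By Proposition~\ref{prop: criterion}, its core is a non-empty closed convex subset of $C$ without extreme points, which is a contradiction.
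\end{proof}

\section{Banach lattices}\label{sec: lattices}

An order continuous lattice with a weak unit maps injectively into an $L_1$-space. The dichotomy leaves only the sets on which this map is compact, and these can be treated by the disjointification method of Kadec and Pe\l czy\'nski.

\begin{theorem}\label{thm: lattices}
An order continuous Banach lattice $E$ contains no exceptional set.
\end{theorem}
\begin{proof}
Suppose that $C\subset E$ is exceptional. We may assume that $C$ and $E$ are separable, so that $E$ has a weak unit. By \cite[Theorem~1.b.14]{LT}, we may regard $E$ as an ideal of functions over a probability measure $\lambda$, with continuous inclusions $L_\infty(\lambda)\subset E\subset L_1(\lambda)$. The space $L_1(\lambda)\oplus\ell_2$ embeds into an $L_1$-space, so it contains no exceptional set by Theorem~\ref{thm: preduals}. By Theorem~\ref{thm: dichotomy}, we may assume that $C$ is relatively compact in $L_1(\lambda)$. The inclusion into $L_1(\lambda)$ is then weak-to-norm continuous on $C-C$.

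Consider the following rule for bushes in $C$. Before step $n$, use order continuity to choose $\eps_n>0$ such that
$$\|f\chi_A\|_E\le4^{-n}\quad\text{whenever }f\in\bigcup_{i<n}\aco F_i\text{ and }\lambda(A)\le\eps_n,$$
and require that $\|f\|_{L_1(\lambda)}<2^{-n}\eps_n$ for $f\in F_n$. By Theorem~\ref{thm: S} and Lemmas~\ref{lem: T}, \ref{lem: existence} and \ref{lem: tight}, some separated and tight bush $(x_t)$ in $C$ obeys this rule. In view of Proposition~\ref{prop: criterion}, it suffices to show that this bush is divisible.

Let $\mu$ be convergent, and put $d_n:=\bar x_n(\mu)-\bar x_{n-1}(\mu)$ and $A_n:=\{|d_n|>2^{-n}\}$. By \eqref{eq: increments}, $\lambda(A_n)\le\eps_n$. The functions $e_n:=d_n\chi_{A_n\setminus\bigcup_{i>n}A_i}$ are disjoint, and
$$\|d_n-e_n\|_E\le2^{-n}\|1\|_E+\sum_{i>n}4^{-i}.$$
Hence $\sum e_n$ converges. By disjointness all its subseries converge, and so do all subseries of $\sum d_n$. If $\mu[t]>0$, then the $n$-th increment of $\mu[t]\bar x_n(\mu_t)$ equals $d_n$ when $s_n$ descends from $t$, and vanishes when $s_n$ and $t$ are incomparable. Only finitely many other indices remain, so $\mu_t$ is convergent.
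\end{proof}

\section{Twisted sums}\label{sec: sums}

Recall that $X$ is a \emph{twisted sum} of $N$ and $Y$ if $N$ is a closed subspace of $X$ and $X/N$ is isomorphic to $Y$. Direct sums are a special case. Let $\mathfrak K$ be the class of Banach spaces $X$ such that $X\oplus\ell_2$ contains no exceptional set.

\begin{theorem}\label{thm: sums}
The class $\mathfrak K$ contains the spaces of Theorems~\ref{thm: preduals} and \ref{thm: lattices} and all strongly regular spaces. It is stable under isomorphisms, closed subspaces and twisted sums.
\end{theorem}
\begin{proof}
If $E$ is an order continuous lattice, then so is $E\oplus\ell_2$. The space $(M_*/N)\oplus\ell_2$ embeds into $(M_*\oplus L_1[0,1])/N$. If $X$ is strongly regular, then so is $X\oplus\ell_2$, and Theorem~\ref{thm: S} applies. Indeed, a bounded convex subset of $X\oplus\ell_2$ has an open slice with small projection onto $\ell_2$. Inside it there is a small convex combination of relatively weakly open sets, and each of these sets contains a convex combination of slices by Bourgain's lemma \cite[Lemma~II.1]{GGMS}.

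Only stability under twisted sums remains to be proved. Let $N$ and $X/N$ belong to $\mathfrak K$, and suppose that $X\oplus\ell_2$ contains an exceptional set. Apply Theorem~\ref{thm: dichotomy} to the quotient map onto $(X/N)\oplus\ell_2$. Alternative (b) contradicts $X/N\in\mathfrak K$. By Lemma~\ref{lem: kernel}, alternative (a) contradicts $N\in\mathfrak K$.
\end{proof}

\section{Examples}\label{sec: examples}

\subsection{Complemented subspaces of Banach lattices}
For complemented subspaces no assumption on the lattice is needed.

\begin{corollary}
A complemented subspace of a Banach lattice has the KMP if and only if it has the RNP.
\end{corollary}
\begin{proof}
A space with the KMP does not contain $c_0$. By a theorem of Figiel, Johnson and Tzafriri (see \cite[Proposition~1.c.6]{LT}), a complemented subspace of a Banach lattice which does not itself contain $c_0$ embeds into an order continuous lattice. Now apply Theorem~\ref{thm: lattices}.
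\end{proof}

Every $\mathcal L_1$-space embeds into an $L_1$-space, so the two properties coincide for $\mathcal L_1$-spaces as well. An infinite-dimensional complemented subspace of $L_1[0,1]$ with the RNP is isomorphic to $\ell_1$ \cite{LS}, and we conclude that the KMP suffices for this.

\subsection{Translation invariant spaces}
Let $G$ be a compact metrizable abelian group. A subset $\Lambda$ of its dual group is a \emph{Riesz set} if every measure with spectrum in $\Lambda$ is absolutely continuous. This happens exactly when $L^1_\Lambda(G)$ has the RNP \cite{LP}, and in that case $L^1_\Lambda(G)$ is a separable dual space. Theorem~\ref{thm: preduals} therefore gives the following.

\begin{corollary}
The space $L^1_\Lambda(G)$ has the KMP if and only if $\Lambda$ is a Riesz set. If $\Lambda$ is a Riesz set, then the KMP and the RNP coincide for the closed bounded convex subsets of $L^1(G)/L^1_\Lambda(G)$. In particular, they coincide for those of $L_1/H^1_0$.
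\end{corollary}

\subsection{Spaces with the SD2P}
Recall that $X$ has the SD2P if every finite convex combination of slices of $B_X$ has diameter two. Spaces with the Daugavet property have the SD2P (see \cite{CLL}).

\begin{corollary}
Let $X\in\mathfrak K$ have the SD2P. Then the closure of every finite convex combination of slices of $B_X$ contains a non-empty closed convex set without extreme points.
\end{corollary}
\begin{proof}
A slice of such a combination contains a convex combination of non-empty relatively weakly open subsets of $B_X$. By Bourgain's lemma it has diameter two. So the closure of the combination is not dentable. It fails the RNP, and hence the KMP.
\end{proof}

The proof of Proposition~\ref{prop: divisible} uses the order of $M_*$ in an essential way, and it does not answer the following.

\begin{ques}
Are the KMP and the RNP equivalent for all $L$-embedded Banach spaces? Are they equivalent for all Banach spaces of finite cotype?
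\end{ques}

\end{document}
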